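\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ccd}{\mathrm{cd}}
\newcommand{\PD}{\textup{PD}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}

\title{The Singer conjecture for residually finite $\PD^3$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that all $L^2$-Betti numbers of a residually finite 3-dimensional Poincar\'e duality group vanish. The main step, which needs no residual hypothesis, is that the largest locally indicable quotient of an orientable $\PD^3$-group is the fundamental group of a closed 3-manifold.

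We deduce that the finitely generated subgroups of geometric dimension 2 in a residually finite orientable $\PD^3$-group are 3-manifold groups.
\end{abstract}

\maketitle

The fundamental group of a closed aspherical $n$-manifold satisfies Poincar\'e duality, and a group with this homological property is called a $\PD^n$-group. It is not known whether dimension 3 admits any other examples. The subject therefore advances by recovering theorems of 3-manifold topology from duality alone, as Bieri and Hillman \cite{BH} did for subnormal subgroups, and Castellano and Zalesskii \cite{CZ} did in the pro-$p$ setting (see \cite{Hi,Wa} for surveys).

One such theorem is the vanishing of the $L^2$-Betti numbers, which is the Singer conjecture in dimension 3. For manifolds it is due to Lott and L\"uck \cite{LL} and rests on geometrization. For finite aspherical Poincar\'e complexes the conjecture was recently proved in dimension 4 \cite{OA}. To our knowledge it has remained open for $\PD^3$-groups, including residually finite ones; the vanishing of $L^2$-Betti numbers appears, for instance, as a hypothesis in the fibring theorems of \cite{FIK}.

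\smallskip

In this article we work with abstract $\PD^3$-groups, which need not be finitely presented, and study them through their subgroups of finite index. Our main result is the following (see Theorem~\ref{thm:singer}):

\begin{thm}
Let $G$ be a residually finite $\PD^3$-group. Then $b_i^{(2)}(G)=0$ for all $i$.
\end{thm}

Equivalently, the first Betti number grows sublinearly along every residual chain of $G$. In particular, the profinite completion of $G$ is not that of a non-abelian free group or of a hyperbolic surface group. The proof is based on a structure theorem (see Theorem~\ref{thm:quotient}):

\begin{thm}
The largest locally indicable quotient of an orientable $\PD^3$-group is a free product of finitely many groups, each of which is infinite cyclic or the fundamental group of a closed Haken 3-manifold.
\end{thm}

We obtain it by building a Haken hierarchy, a strategy proposed for $\PD^3$-groups by Thomas \cite{Th} and by Kapovich and Kleiner \cite{KK}. It has to be carried out over $\Q$, because only rational duality passes to the quotient. If $b_1^{(2)}(G)>0$, the structure theorem makes $G$ a limit of groups that split over finite subgroups of bounded order. Sela's methods for limit groups then give a contradiction.

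\smallskip

The main result has the following consequence for subgroups (see Corollary~\ref{cor:subgroups}):

\begin{thm}
Let $G$ be a residually finite orientable $\PD^3$-group and let $H\leq G$ have a classifying space of dimension at most 2.
\begin{enumerate}
\item If $H$ is finitely generated, it is the fundamental group of a compact 3-manifold.
\item If $H$ is normal and $G/H\cong\Z$, then $G$ is the fundamental group of a closed 3-manifold.
\end{enumerate}
\end{thm}

\subsection*{Notations}
Homology, cohomological dimension and the properties $\FP$ and $\FP_2$ are taken over $\Q$. A group is \emph{locally indicable} if each non-trivial finitely generated subgroup maps onto $\Z$. A \emph{surface group} is the fundamental group of a closed aspherical surface. A \emph{residual chain} is a descending sequence of normal subgroups of finite index with trivial intersection. Actions on trees are without inversions unless we say otherwise.

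By the theorems of Grushko and Stallings, a finitely generated torsion-free group is the free product of a free group and finitely many one-ended groups. We call the latter its \emph{one-ended factors}.

\section{Preliminaries}

\subsection{Poincar\'e duality over $\Q$}
By a \emph{rational $\PD^3$-group} we mean a torsion-free group $G$ of type $\FP$ such that $H^i(G;\Q G)$ is zero for $i\neq3$ and is the trivial module $\Q$ for $i=3$. Such a group is one-ended, and $H^i(G;M)\cong H_{3-i}(G;M)$ naturally in $M$. Every orientable $\PD^3$-group is an example.

A \emph{pair} $(P,\Sigma)$ consists of a connected aspherical complex $P$ with torsion-free fundamental group $\pi$ and a non-empty closed orientable surface $\Sigma\subset P$, possibly disconnected. We require a class $\mu\in H_3(P,\Sigma)$, with non-zero boundary on each component of $\Sigma$, whose cap product gives isomorphisms
$$H^i(P;M)\cong H_{3-i}(P,\Sigma;M)$$
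for all $\Q\pi$-modules $M$. Then also $H^i(P,\Sigma;M)\cong H_{3-i}(P;M)$, and $\pi$ is of type $\FP$ (cf.\ \cite[\S1]{Wa}). We write $\wt\Sigma$ for the preimage of $\Sigma$ in the universal cover $\wt P$.

The pair is \emph{incompressible} if the components of $\Sigma$ are aspherical and $\pi_1$-injective. In that case we call $(\pi,\Omega)$ a \emph{$\PD^3$-pair}, where $\Omega$ is the set of components of $\wt\Sigma$. For $C\leq\pi$, duality and Shapiro's lemma give an exact sequence
\begin{equation}\label{eq:pair}
H_{3-i}(C)\to H^i(\pi;\Q[\pi/C])\to H_{2-i}(C;\Q\Omega)\to H_{2-i}(C).
\end{equation}
It also holds for a rational $\PD^3$-group $\pi$, with $\Omega=\emptyset$.

\begin{proposition}[\cite{St}, \cite{BE}, \cite{Bo}]\label{prop:pd}
Let $G$ be a rational $\PD^3$-group.
\begin{enumerate}
\item Subgroups of infinite index in $G$ have $\ccd\leq2$.
\item Let $H$ be torsion-free, one-ended and of type $\FP$, with $\ccd(H)\leq2$, and let $\Omega$ be an $H$-set with finitely many orbits. Then $(H,\Omega)$ is a $\PD^3$-pair if and only if $H^2(H;\Q H)\cong\ker(\Q\Omega\to\Q)$.
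\item The fundamental group of the double of an incompressible pair is a rational $\PD^3$-group.
\item Suppose that $G$ acts minimally and without a fixed point on a tree, with surface groups as edge stabilizers. Then each vertex stabilizer forms a $\PD^3$-pair with the set of edges at that vertex.
\end{enumerate}
\end{proposition}

The arguments of \cite[\S\S4, 6, 8]{BE} are written over $\Z$ and apply unchanged over $\Q$. That torsion-free $\PD^2$-groups over $\Q$ are surface groups is Bowditch's theorem \cite{Bo}.

\subsection{Splittings}
Let $S\leq\Gamma$. A subset of $\Gamma$ is \emph{$S$-finite} if it lies in finitely many cosets $S\gamma$. We write $U^*$ for the complement of a set $U$.

\begin{proposition}[\protect{\cite[Theorem~2.8]{SS}}]\label{prop:SS}
Let $S\leq\Gamma$ be finitely generated groups and let $U=SU\subset\Gamma$. Suppose that neither $U$ nor $U^*$ is $S$-finite. Suppose also that, for every $\gamma\in\Gamma$, the set $U\triangle U\gamma$ and at least one of the four sets $U^{(*)}\cap\gamma U^{(*)}$ are $S$-finite. Then $\Gamma$ splits over a subgroup commensurable with $S$.
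\end{proposition}

\begin{proposition}[\protect{\cite[Theorem~III.2.6]{MS}}]\label{prop:curves}
A minimal action of a surface group on a tree with infinite cyclic edge stabilizers is dual to a finite family of disjoint essential two-sided simple closed curves.
\end{proposition}

\begin{proposition}[\protect{\cite[Theorem~5.1, Corollary~5.2]{Gu}}]\label{prop:rips}
Let a finitely generated group $A$ act minimally and without a fixed point on an $\R$-tree which is not a line. Suppose that tripod stabilizers are trivial, and that an arc with non-trivial stabilizer has the same stabilizer as each of its subarcs. Then $A$ splits over a subgroup $C$ having a normal subgroup $E$ such that $E$ fixes an arc and $C/E$ is cyclic, possibly trivial.
\end{proposition}

\subsection{$L^2$-Betti numbers}
We refer to \cite{Lu2} for their basic properties.

\begin{proposition}[\cite{Lu}, \cite{LL}, \cite{He2}, \cite{JLA}]\label{prop:L2}
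The following hold.
\begin{enumerate}
\item If $G$ is of type $\FP_2$ and $(G_i)$ is a residual chain, then $b_1(G_i)/[G:G_i]$ tends to $b_1^{(2)}(G)$.
\item The fundamental group of a closed Haken 3-manifold is residually finite and has $b_1^{(2)}=0$.
\item If $H$ is locally indicable, then $\Q H$ embeds in a division ring.
\end{enumerate}
\end{proposition}

\section{Subgroups of $\PD^3$-groups}

Let $G$ be a rational $\PD^3$-group and $X$ its Cayley graph for a finite generating set. Let $H\neq1$ be a subgroup of infinite index, with $r$-neighbourhood $N_r(H)$ in $X$. A component of $X\setminus N_r(H)$ is \emph{deep} if it lies in no $N_s(H)$. Let $\Omega_r$ be the $H$-set of deep components.

The edges leaving $N_r(H)$ form finitely many $H$-orbits. Hence so do the components, and the natural maps $\Omega_{r+1}\to\Omega_r$ are onto. Moreover, the stabilizer of $U\in\Omega_r$ has finitely many orbits on the set $\delta U$ of edges joining $U$ to $U^*$. This stabilizer is infinite, because $G$ is one-ended.

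\begin{lemma}\label{lem:ends}
Put $E(M)=\varinjlim\Hom_H(\Q\Omega_r,M)$ for a $\Q H$-module $M$. There is a natural exact sequence
$$0\to M^H\to E(M)\to H_2(H;M)\to H^1(H;M).$$
The last map is injective if no $h\neq1$ in $H$ fixes a non-zero element of $M$.
\end{lemma}
\begin{proof}
Let $\cF$ consist of the functions $f\colon G\to M$ with $f(hx)=hf(x)$ for $h\in H$, and let $\cF_0$ consist of those supported in some $N_r(H)$. Under right translation these are the coinduced and the induced $G$-module. So
$$H^i(G;\cF)=H^i(H;M),\qquad H^i(G;\cF_0)\cong H_{3-i}(H;M).$$
A $G$-invariant element of $\cF/\cF_0$ is represented by a function that is locally constant outside some $N_r(H)$, and it is determined by the values on deep components. Thus $(\cF/\cF_0)^G=E(M)$. Since $\cF_0^G=0$, the long exact cohomology sequence gives the first assertion. In the situation of the second, $E(M)=0$.
\end{proof}

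The next proof ends with an argument of Jaikin-Zapirain and Linton \cite{JL}.

\begin{proposition}\label{prop:FP}
Every finitely generated locally indicable subgroup $H$ of $G$ is of type $\FP$.
\end{proposition}
\begin{proof}
We may assume that $H\neq1$ has infinite index. There is then an exact sequence of right modules
$$0\to J\to\Q H^d\to\Q H\to\Q\to0$$
with $J$ projective. Let $\mathcal D\supset\Q H$ be a division ring. By Lemma~\ref{lem:ends}, $H_2(H;\mathcal D)$ embeds $\mathcal D$-linearly in $H^1(H;\mathcal D)$, which has dimension at most $d$. So $J\otimes_H\mathcal D$ has dimension at most $2d$, and is spanned by a finitely generated submodule $J_0\subset J$.

A homomorphism $J\to\Q H\subset\mathcal D$ that vanishes on $J_0$ is therefore zero. Write $J$ as a direct summand of a free module. Almost all coordinates vanish on $J_0$, hence on $J$. So $J$ is finitely generated.
\end{proof}

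The following is the core theorem of Kapovich and Kleiner \cite{KK}. We include a short proof over $\Q$.

\begin{proposition}\label{prop:core}
Let $H\leq G$ be one-ended, of type $\FP$ and of infinite index. For all large $r$, the map $\Omega_{r+1}\to\Omega_r$ is bijective and $(H,\Omega_r)$ is a $\PD^3$-pair. Moreover $|\Omega_r|\geq2$, with equality if $H$ is a surface group.
\end{proposition}
\begin{proof}
The homology and cohomology of $H$ commute with products, and so does $E$ by Lemma~\ref{lem:ends}. The identity maps of the modules $\Q\Omega_r$ thus define an element of $E(\prod_r\Q\Omega_r)$, which is represented at some level $s$. For $r\geq s$ the identity of $\Q\Omega_r$ then factors through $\Q\Omega_s$, so $\Omega_r\to\Omega_s$ is bijective.

Put $\Delta=\ker(\Q\Omega_s\to\Q)$ and $D=H^2(H;\Q H)\neq0$. Dualizing a finite projective resolution of length 2 gives $H_2(H;M)\cong\Hom_H(D,M)$. For injective $M$, Lemma~\ref{lem:ends} gives $H_2(H;M)\cong\Hom_H(\Delta,M)$. Left exact functors that agree naturally on injective modules are isomorphic, so $\Delta\cong D$. Now apply Proposition~\ref{prop:pd}(2), and note that $\dim D=1$ for a surface group.
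\end{proof}

\section{Walls in $\PD^3$-groups}

In this section $G$ is a locally indicable rational $\PD^3$-group, and $\Gamma$ is either $G$ or a semidirect product $G\rtimes C_2$. We take the generating set invariant under $C_2$, so that $\Gamma$ acts on $X$. We write $A\preceq B$ if $A\subset N_r(B)$ for some $r$.

A \emph{half-space} is a set $W$ of vertices, invariant under a surface group $S\leq G$, such that $\delta W/S$ is finite and neither $W\preceq S$ nor $W^*\preceq S$. Its \emph{wall} is $w=\{W,W^*\}$; we always match capital and small letters in this way. The \emph{carrier} $|w|$ is the smallest connected neighbourhood $N_r(\delta W)$. The stabilizer $G_w$ of $W$ in $G$ acts cocompactly on $|w|$, so it is a surface group.

If $H\leq G$ is finitely generated, one-ended and of infinite index, the deep components given by Proposition~\ref{prop:core} are half-spaces. Their walls are the \emph{boundary walls} of $H$. The same proposition, applied to $S$, shows that for large $r$ a half-space $W$ contains exactly one deep component $W_r$ of $X\setminus N_r(S)$. It is $S$-invariant, so $W\preceq W_r$.

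We say that $v$ is \emph{nested} with $w$ if $|v|\preceq W$ or $|v|\preceq W^*$. Otherwise $v$ \emph{crosses} $w$.

\begin{lemma}\label{lem:walls}
Let $u,v,w$ be walls.
\begin{enumerate}
\item Being nested is a symmetric relation.
\item If $|u|\preceq W$ and $|v|\preceq W^*$, then $u$ and $v$ are nested.
\item If $v$ crosses $w$, then $|v|\cap|w|$ and $G_v\cap G_w$ are infinite.
\item In a union of finitely many $\Gamma$-orbits of walls, those whose carriers meet $|v|$ form finitely many $G_v$-orbits.
\end{enumerate}
\end{lemma}
\begin{proof}
If $V\preceq W$, then $(W^*)_r\subset V^*$ for large $r$, so $W^*\preceq V^*$. Now suppose $|v|\preceq W$. For large $r$ the connected set $(W^*)_r$ misses $|v|$, so it lies on one side of $v$, say in $V^*$. Then $W^*\preceq V^*$ and $V\preceq W$. In particular $|w|\preceq V^*$, which proves (1). In (2) we may name the sides so that $U\preceq W\preceq V^*$, and the claim follows.

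The carrier $|v|$ is one-ended. If $|v|\cap|w|$ were finite, all but finitely many vertices of $|v|$ would lie on one side of $w$. Since $G_v\cap G_w$ acts cocompactly on $|v|\cap|w|$, this proves (3). In (4), each vertex lies in only finitely many of the carriers, and $G_v$ is cocompact on $|v|$.
\end{proof}

Suppose that $G$ acts minimally on a tree, and let $e$ be an edge such that $G_e$ is a surface group. For a vertex $o$, the elements $x\in G$ with $xo$ on a given side of $e$ form a half-space. Changing $o$ changes it only within a neighbourhood of $G_e$. We denote its wall by $w_e$.

\begin{lemma}\label{lem:axis}
A wall $v$ crosses $w_e$ if and only if $e$ lies on the axis of an element of $G_v$.
\end{lemma}
\begin{proof}
If $e$ lies on no such axis, then $G_v$ preserves a subtree on one side of $e$, so the walls are nested. If $e$ lies on the axis of $g$, then the points $g^no$ go arbitrarily far from $e$ on both sides. Since the orbit map is Lipschitz, $\langle g\rangle$ lies in no neighbourhood of either half-space.
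\end{proof}

The next proof groups walls into classes connected by crossings, as in the regular neighbourhoods of Scott and Swarup \cite{SS2}. The point is to do this only for the walls in a wide band of heights.

\begin{theorem}\label{thm:split}
Let $\varphi\colon\Gamma\to\Z$ be a homomorphism and let $t\in G$ satisfy $\varphi(t)\neq0$. Then $\Gamma$ acts minimally on a tree with one orbit of edges, so that the groups $G_e$ are surface groups and $t$ is hyperbolic.
\end{theorem}
\begin{proof}
We may assume that $\varphi$ is onto. Put $K=G\cap\ker\varphi$.
\begin{description}[style=unboxed,leftmargin=0cm]
\item[Step 1] \emph{There are an integer $c$ and a union $\cW_0$ of finitely many $\ker\varphi$-orbits of walls such that $|\varphi|\leq c$ on their carriers, and any two vertices $x,y$ with $\varphi(x)<-c$ and $\varphi(y)>c$ are separated by a wall of $\cW_0$.}

Let $M$ be an injective $\Q K$-module containing the trivial module $\Q$. The characteristic function $f$ of $\{\varphi>0\}$ defines a class $z\in H_2(K;M)$, as in Lemma~\ref{lem:ends}. This class comes from a finitely generated subgroup of $K$. So it is a sum of images of classes $z_j\in H_2(C_j;M)$, where the $C_j$ are the one-ended factors of that subgroup.

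As $M$ is injective over $\Q C_j$, Lemma~\ref{lem:ends} shows that $z_j$ is defined by a $C_j$-equivariant function $f_j\colon G\to M$. We may take $f_j$ constant on each deep component of $X\setminus N_r(C_j)$, for some large $r$, and zero elsewhere. The map of induced modules corresponding to $C_j\leq K$ is summation over $K/C_j$. Hence there is a function $f_0$, supported in a neighbourhood of $K$, such that
$$f(y)-f(x)=f_0(y)-f_0(x)+\sum_j\sum_{k\in K/C_j}k\bigl(f_j(k^{-1}y)-f_j(k^{-1}x)\bigr)$$
for all $x,y$. If $c$ is large and $x,y$ are as above, then some term of the double sum is non-zero. So we can take for $\cW_0$ the $\ker\varphi$-translates of the walls of these deep components.

\item[Step 2] Put $\cW_n=\gamma\cW_0$, where $\varphi(\gamma)=n$, and let $\cW$ be the union of the $\cW_n$ with $|n|\leq2c$. Join two walls of $\cW$ by an edge when they cross. Let $\cB$ be a component of this graph and $L$ its stabilizer in $K$. Then $L$ contains $G_w$ for each $w\in\cB$.

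By Lemma~\ref{lem:walls}(4), $L$ acts cocompactly on the connected graph $\cB$. The vertex stabilizers are finitely generated, hence so is $L$. If $L$ acts on a tree with trivial edge stabilizers, each $G_w$ fixes a unique vertex, and by Lemma~\ref{lem:walls}(3) this vertex does not depend on $w\in\cB$. So $L$ fixes it. Thus $L$ is one-ended, and it has boundary walls.

\medskip
{\bf Claim.} A wall $v$ that is nested with every member of $\cB$ is nested with every boundary wall $u$ of $L$.
\medskip

By Lemma~\ref{lem:walls}(2) and connectedness, we may assume $|w|\preceq V$ for all $w\in\cB$. We check that one neighbourhood of $V$ contains all these carriers. This is clear if $\cB$ has one member. Otherwise no $|w|$ lies in $V^*$, again by Lemma~\ref{lem:walls}(2). So the carriers that miss $|v|$ lie in $V$, and the others are uniformly close to $V$ by Lemma~\ref{lem:walls}(4). Hence $|u|\preceq L\preceq V$, which proves the claim.

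Consequently $u$ is nested with every wall of $\cW$. For walls outside $\cB$ this is the claim, and for $w\in\cB$ it holds because $G_w\leq L$ lies on one side of $u$.

\item[Step 3] \emph{Every boundary wall $u$ of $L$ is nested with all its $\Gamma$-translates.}

Let $w_-\in\cW_a$ and $w_+\in\cW_b$, with $a<-2c$ and $b>2c$. Their carriers are connected and miss those of $\cW_0$. By Step 1 there is $w\in\cW_0$ with $|w_+|\subset W$ and $|w_-|\subset W^*$. Since $u$ is nested with $w$, Lemma~\ref{lem:walls}(2) shows that $u$ cannot cross both $w_-$ and $w_+$.

After changing the sign of $\varphi$ if necessary, $u$ is therefore nested with all walls of $\cW_n$ for all $n\leq2c$. If $\varphi(\gamma)\geq0$, then $\gamma u$ is nested with every member of $\cB$, and hence with $u$. Translating by $\gamma^{-1}$ gives the remaining cases.

\item[Step 4] Join the powers of $t$ by a $t$-invariant path. Its two tails miss the carriers of $\cW_0$, so some $w\in\cW_0$ separates them. Take for $\cB$ the component containing $w$, and take $r$ large, with $|w|\subset N_r(L)$. The tails eventually lie in different deep components of $X\setminus N_r(L)$. Let $U$ be one of these two components.

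By Step 3, Proposition~\ref{prop:SS} applies to $S=G_u$ and the preimage of $U$ under the orbit map $\Gamma\to X$. We obtain a splitting of $\Gamma$ with an edge $e$ whose stabilizer is commensurable with $S$. There are only two deep components for $S$, so $w_e$ agrees with $u$ outside a neighbourhood of $S$. Thus, for any vertex $o$ of the tree, $e$ separates $t^no$ from $t^{-n}o$ when $n$ is large. So $t$ is hyperbolic.\qedhere
\end{description}
\end{proof}

\section{Hierarchies of $\PD^3$-pairs}

A pair $(P,\Sigma)$ is \emph{realizable} if $P$ is homotopy equivalent, relative to $\Sigma$, to a compact 3-manifold with boundary $\Sigma$.

\begin{lemma}\label{lem:cut}
Let $(P,\Sigma)$ be a pair and $F$ a compact connected surface with $\partial F\neq\emptyset$. Let $\pi$ act on a tree $T$ with one orbit of edges, an edge $e$ having stabilizer $\pi_1F$. Let $q\colon\wt\Sigma\to T$ be equivariant and transverse to the midpoints of edges. Suppose that the preimage of the midpoint of $e$ is $\pi_1F$-equivariantly homeomorphic to $\partial\wt F$.

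Then $P\simeq Z\cup_{\Sigma'}P'$ relative to $\Sigma$, where $Z=(\Sigma\times I)\cup(F\times I)$ is a compact orientable 3-manifold with boundary $\Sigma\sqcup\Sigma'$. The components of $(P',\Sigma')$ are pairs, and their groups are vertex stabilizers of $T$.
\end{lemma}
\begin{proof}
The preimages of the midpoints cover a system of circles in $\Sigma$, which is identified with $\partial F$. Attach $F\times I$ to $\Sigma$ along a neighbourhood $\partial F\times I$ of these circles. Let $\Sigma'$ be obtained from $\Sigma$ by replacing $\partial F\times I$ with $F\times\partial I$.

After a homotopy, $q$ extends equivariantly to the resulting $\pi$-cover of $\Sigma\cup(F\times I)$, sending each copy of $\wt F\times I$ to its own edge and the cover of $\Sigma'$ to vertices. Attach free orbits of cells to make the preimage of each vertex contractible. The result is a tree of contractible spaces. So its quotient $P'\cup(F\times I)$ is equivalent to $P$ relative to $\Sigma$, and we identify the two. Adding a collar on $\Sigma$ gives $Z$.

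The image of $\mu$ in $H_3(F\times I,\partial(F\times I))$ is non-zero, because its boundary is non-zero along $\partial F\times I$. Hence $F$ and $Z$ are orientable, and the image $\mu'$ of $\mu$ in $H_3(P',\Sigma')$ has non-zero boundary on every component of $\Sigma'$. Cap product maps the cohomology sequence of $(P,P')$ to the homology sequence of $(P,\Sigma\cup(F\times I),\Sigma)$. By duality for $P$ and $F\times I$ and the five lemma, $\mu'$ gives duality for all $\Q\pi$-modules. This suffices, since a module over a subgroup is a direct summand of the restriction of its induced module.
\end{proof}

We say that $P'$ is obtained by \emph{cutting along $F$}. If all components of $(P',\Sigma')$ are realizable, then so is $(P,\Sigma)$. The next lemma is a form of the algebraic loop theorem of \cite{CG,Cr}.

\begin{lemma}\label{lem:disc}
Let $(P,\Sigma)$ be a pair. Then it is realized by a ball, or it is incompressible, or it can be cut along a disc whose boundary is essential in $\Sigma$.
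\end{lemma}
\begin{proof}
If $\pi=1$, then duality shows that $\Sigma$ is a single sphere, and the pair is realized by a ball. Otherwise $\pi$ is infinite, and $H_2(\wt\Sigma)\cong H^0(\pi;\Q\pi)=0$. So $\wt\Sigma$ has no compact component. As $H^i(P,\Sigma;\Q\pi)=0$ for $i=1,2$, restriction is an isomorphism
\begin{equation}\label{eq:res}
H^1(P;\Q\pi)\cong H^1_c(\wt\Sigma).
\end{equation}
Every compactly supported 1-cocycle on $\wt\Sigma$ therefore extends over the contractible space $\wt P$, and so is an ordinary coboundary. Hence each simple closed curve in $\wt\Sigma$ separates its component, and the components are planar.

Suppose that the pair is not incompressible. By Maskit's planarity theorem \cite{Ma}, the group of a regular planar cover of a closed orientable surface is normally generated by powers of simple loops. As $\pi$ is torsion-free, some essential simple closed curve $\alpha\subset\Sigma$ lifts to a circle $\wt\alpha$. Triangulate $\Sigma$ so that $\alpha$ is transverse to the edges and meets each triangle in at most one arc.

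Let $\mathcal A$ be the ring of functions $f$ from the vertices of $\wt\Sigma$ to $\Q$ such that, for any two vertices $x,y$, we have $f(gx)=f(gy)$ for almost all $g\in\pi$. Its quotient by the constant and the finitely supported functions is $H^1(\pi;\Q\pi)$. So \eqref{eq:res} says that the coboundary maps $\mathcal A/\Q$ bijectively onto the finitely supported 1-cocycles of $\wt\Sigma$.

Choose $f\in\mathcal A$ whose coboundary is dual to $\wt\alpha$, with values $0$ and $1$ next to $\wt\alpha$. The characteristic function of $A=\{f\geq1\}$ lies in $\mathcal A$ and has the same coboundary. For $g\neq1$, choose $B\in\{A,A^*\}$ missing the triangles met by $g\wt\alpha$, and $B'\in\{gA,gA^*\}$ missing those met by $\wt\alpha$. The characteristic function of $B\cap B'$ has zero coboundary. So it is constant, and $B\cap B'=\emptyset$.

Thus the partitions $\{gA,gA^*\}$ are distinct and pairwise nested, and only finitely many separate two given vertices. They are the edges of a tree \cite[Chapter~II]{DD}. The natural map from $\wt\Sigma$ to this tree has $g\wt\alpha$ as the preimage of the midpoint of the edge indexed by $g$. Now apply Lemma~\ref{lem:cut}.
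\end{proof}

\begin{lemma}\label{lem:surface}
An incompressible pair $(P,\Sigma)$ with locally indicable group $\pi$ can be cut along a surface in such a way that some element of a boundary subgroup is hyperbolic on the tree.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_m$ be the groups of the components of $\Sigma$. By duality, the image of $H_1(\Sigma)$ in $H_1(P)$ has half the dimension of $H_1(\Sigma)$. So we may choose $\varphi\colon\pi\to\Z$ and $t\in S_1$ with $\varphi(t)\neq0$. Put
$$\Gamma=\langle\pi,\rho_1,\dots,\rho_m\mid\rho_i^2=1,\ [\rho_i,S_i]=1\rangle=\Lambda\rtimes\pi.$$
Here $\Lambda$ is the free product of the groups $\langle\rho\rangle$, for $\rho$ in the set $\cR$ of $\pi$-conjugates of the $\rho_i$. We identify $\cR$ with the set of components of $\wt\Sigma$.

The words of even length in $\Lambda$ form a free group $\Lambda^+$, and $G=\Lambda^+\rtimes\pi$ is the group of the double of $P$. So $G$ is a locally indicable rational $\PD^3$-group and $\Gamma=G\rtimes C_2$. Extend $\varphi$ by zero on $\Lambda$, and let $T$ be the tree given by Theorem~\ref{thm:split}.

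The group $\Gamma$ also acts, with inversions, on the Bass--Serre tree $T'$ of the double. A vertex $o$ has stabilizer $\pi$, and $\Lambda$ is simply transitive on vertices. Each involution $\rho$ inverts exactly one edge $\varepsilon_\rho$, and every edge arises from exactly one involution. The edges at $o$ correspond to $\cR$. The stabilizer $S_\rho$ of $\varepsilon_\rho$ in $G$ is the centralizer of $\rho$ in $G$, and is conjugate to some $S_i$.

By Lemmas~\ref{lem:walls}(1) and~\ref{lem:axis}, an edge $e$ of $T$ lies on an axis of $S_\rho$ if and only if $\varepsilon_\rho$ lies on an axis of $G_e$. Since $t$ is hyperbolic and $\Gamma$ is transitive on the edges of $T$, each $G_e$ has a non-trivial minimal subtree $T'_e\subset T'$. It is invariant under $\Gamma_e$. We claim that
\begin{equation}\label{eq:mirror}
\rho e=e\iff\varepsilon_\rho\subset T'_e\iff e\text{ lies on an axis of }S_\rho.
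\end{equation}
Indeed, a $\rho$-invariant subtree of $T'$ contains $\varepsilon_\rho$. Conversely, the fixed subtree $T^\rho$ is non-empty and $S_\rho$-invariant, so it contains all axes of $S_\rho$.

Choose $e$ with $o\in T'_e$, and put $\pi_e=\pi\cap\Gamma_e$. By \eqref{eq:mirror}, $\Lambda\cap\Gamma_e$ is transitive on the vertices of $T'_e$. Hence $\Gamma_e=(\Lambda\cap\Gamma_e)\rtimes\pi_e$.

The group $\Gamma_e$ has no non-trivial finite normal subgroup, since such a subgroup would have order 2 and would fix a unique point of $T'$. By Nielsen realization \cite{Ke}, or by Bieberbach's theorem in the flat case, $\Gamma_e$ is a discrete group of isometries of the hyperbolic or Euclidean plane. The centralizer of an involution preserves a point or a line. So the edge stabilizers $S_\rho\cap G_e$ of $G_e$ on $T'_e$ are cyclic. They are non-trivial because $G_e$ is one-ended.

We now use Proposition~\ref{prop:curves} twice. Applied to $G_e$ and $T'_e$, it gives a compact surface $F$ with $\pi_1F=\pi_e$, such that the lines of $\partial\wt F$ are indexed equivariantly by $\cR\cap\Gamma_e$. It also applies to $S_\rho$ and $T^\rho$, which is minimal by \eqref{eq:mirror}. This gives a $\pi$-equivariant map $\wt\Sigma\to T$ under which the preimage of the midpoint of an edge $e'$ consists of one line for each $\rho\in\cR\cap\Gamma_{e'}$.

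As $\Lambda$ is generated by elliptic elements, $T/\Lambda$ is a tree. The group $\pi$ is transitive on its edges, and the image of $e$ has stabilizer $\pi_e$. Suppose that $\lambda\in\Lambda$ and that $\lambda e$ is fixed by an element of $\cR$. Then $\lambda^{-1}o\in T'_e$, so $\lambda\in\Gamma_e$. Hence the lines over the image of $e$ in $T/\Lambda$ are also indexed by $\cR\cap\Gamma_e$, and their union is equivariantly homeomorphic to $\partial\wt F$. So Lemma~\ref{lem:cut} applies to $T/\Lambda$. The same observation shows that $T^{\rho_1}$ embeds in $T/\Lambda$, so $t$ is hyperbolic on $T/\Lambda$.
\end{proof}

\begin{theorem}\label{thm:pairs}
Every pair with locally indicable group is realizable. Every locally indicable rational $\PD^3$-group is the fundamental group of a closed orientable Haken 3-manifold.
\end{theorem}
\begin{proof}
Cutting along a disc as in Lemma~\ref{lem:disc} lowers the sum of the squares of the genera of the boundary components. So finitely many such cuts turn any pair into balls and incompressible pairs.

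Suppose that the first assertion fails. We obtain an infinite sequence of non-realizable incompressible pairs $(P_n,\Sigma_n)$, where $P_{n+1}$ is a component of the result of cutting $P_n$ as in Lemma~\ref{lem:surface} and then along discs. Each $\Sigma_n$ has a component $\Sigma_n^\circ$ with the following property:
\begin{equation}\label{eq:progress}
\begin{gathered}
\text{no subgroup of finite index in }\pi_1\Sigma_n^\circ\\
\text{is conjugate in }\pi_1P_n\text{ into }\pi_1P_{n+1}.
\end{gathered}
\end{equation}
For any given $k$ we may assume, up to homotopy relative to $\Sigma_0$, that $P_0\supset P_1\supset\dots\supset P_k$. The surfaces $\Sigma_1,\dots,\Sigma_k$ are then disjoint, bicollared and $\pi_1$-injective, so the pieces between them are aspherical.

Represent a non-zero multiple of the class $\mu$ of $P_0$ by a map $f\colon(N,\partial N)\to(P_0,\Sigma_0)$, where $N$ is a compact oriented 3-manifold independent of $k$. Since $P_0$ is aspherical, surgery on spheres allows us to take the components of $N$ irreducible. After a homotopy, $f$ is transverse to $\Sigma_1\cup\dots\cup\Sigma_k$ and the preimage is a closed incompressible surface (see the proof of \cite[Lemma~6.5]{He}).

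By Haken's finiteness theorem \cite[Lemma~13.2]{He}, the number of complementary regions of this surface that are not products between two of its components is bounded in terms of $N$. So, for large $k$, there is $n$ with $1\leq n<k$ such that all regions mapping to the closure of $P_n\setminus P_{n+1}$ are products.

Let $Y$ be the component of this closure that contains $\Sigma_n^\circ$. It also contains a component $\Sigma^\dagger$ of $\Sigma_{n+1}$. Now $Y$ is a connected union of manifolds and pairs along boundary components. So every non-zero class in $H_3(Y,\partial Y)$ has non-zero boundary on each component of $\partial Y$. The image of $\mu$ is non-zero, so some product region represents a non-zero class. One of its ends maps with non-zero degree to $\Sigma_n^\circ$, and the other maps to $\Sigma^\dagger$. This contradicts \eqref{eq:progress}.

Finally, a locally indicable rational $\PD^3$-group splits over a surface group by Theorem~\ref{thm:split}. Realize the vertex pairs given by Proposition~\ref{prop:pd}(4), and glue them by a homeomorphism inducing the given identification of the edge group. The resulting closed manifold is orientable and aspherical, with $b_1>0$, so it is Haken.
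\end{proof}

\section{Locally indicable quotients of $\PD^3$-groups}

For a group $G$, let $R(G)$ be the union of its finitely generated subgroups with finite abelianization. This union is directed. So $R(G)$ is a characteristic subgroup with $H_1(R(G))=0$, and every homomorphism to a locally indicable group kills it.

\begin{lemma}\label{lem:radical}
The group $G/R(G)$ is locally indicable.
\end{lemma}
\begin{proof}
Suppose that the images of $x_1,\dots,x_d$ generate a subgroup with finite abelianization. Then $x_i^m=c_ir_i$ for some $m\geq1$, where $c_i$ lies in the commutator subgroup of $\langle x_1,\dots,x_d\rangle$ and $r_i\in R(G)$. Choose a finitely generated subgroup $H$ with finite abelianization that contains all $r_i$. Then $\langle H,x_1,\dots,x_d\rangle$ has finite abelianization, so $x_i\in R(G)$.
\end{proof}

\begin{theorem}\label{thm:quotient}
Let $G$ be a rational $\PD^3$-group. Then every one-ended factor of $\Pi=G/R(G)$ is the fundamental group of a closed orientable Haken 3-manifold.
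\end{theorem}
\begin{proof}
Let $A$ be a one-ended factor. By Lemma~\ref{lem:radical} and Theorem~\ref{thm:pairs}, it is enough to show that $A$ is a rational $\PD^3$-group.

Since it has a one-ended factor, $\Pi$ is a finite graph of one-ended groups with trivial edge groups. By the Mayer--Vietoris sequence, $H^1(\Pi;\Q\Pi)$ is a free module of finite rank. It equals $H^1(G;\Q\Pi)$, because $H_1(R(G))=0$.

Tensor a finite projective $\Q G$-resolution of $\Q$, of length 3, with $\Q\Pi$. The resulting complex $C$ has $H_0(C)=\Q$ and $H_1(C)=H_1(R(G))=0$. By duality, $H_3(C)=0$ and $H_2(C)$ is a free module $F$ of finite rank. Also $H^2(C;\Q\Pi)=0$ and $H^3(C;\Q\Pi)=\Q$. Adding $F$ to $C_3$ turns $C$ into a finite projective $\Q\Pi$-resolution of $\Q$. Comparing the two complexes gives $H^2(\Pi;\Q\Pi)=0$ and an exact sequence
$$0\to\Hom_\Pi(F,\Q\Pi)\to H^3(\Pi;\Q\Pi)\to\Q\to0.$$

The free factor $A$ is of type $\FP$, with $\ccd(A)\leq3$, and $H^i(A;\Q A)$ embeds in $H^i(\Pi;\Q\Pi)$ for $i\geq2$. So $H^i(A;\Q A)=0$ for $i\neq3$, and $D=H^3(A;\Q A)$ is non-zero. The exact sequence splits over $A$, since $A$ is one-ended and the first term is a free $\Q A$-module. On the other hand, $\Hom_A(D,\Q A)=H_3(A;\Q A)=0$. Hence $D$ embeds in the trivial module $\Q$, as required.
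\end{proof}

\section{$L^2$-Betti numbers of $\PD^3$-groups}

\begin{lemma}\label{lem:limit}
Let a rational $\PD^3$-group $G$ act without a fixed point on trees $T_1,T_2,\dots$. If every $g\neq1$ fixes an edge in only finitely many $T_i$, then $G$ is abelian.
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter on the indices. Call $g$ \emph{hyperbolic} if it is hyperbolic on almost every $T_i$. Call a subgroup \emph{axial} if it is abelian and contains a hyperbolic element.

Let $g$ be hyperbolic. The elements preserving its axis in almost every $T_i$ form an abelian group whose non-trivial elements are hyperbolic. Indeed, squares of reflections and commutators of translations fix edges, and $G$ is torsion-free. It follows that the normalizer of an axial subgroup is axial, and that two axial subgroups with non-trivial intersection generate an axial subgroup.

\medskip
{\bf Claim.} Let $A$ be $G$, or a finitely generated subgroup containing a hyperbolic element. If $A$ is non-abelian, then it splits over a subgroup that is trivial, cyclic or axial.
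\medskip

We use the Bestvina--Paulin construction. Choose a base point in $T_i$ minimizing the largest displacement of the generators of $A$, and rescale so that this displacement is 1. Then $A$ acts without a fixed point on the ultralimit, which is an $\R$-tree.

An element $g\neq1$ that is not hyperbolic fixes exactly one point of almost every $T_i$, and so fixes exactly one point of the limit. Hence, if $g\neq1$ fixes an arc, it is hyperbolic, its rescaled translation lengths tend to 0, and its fixed set is the limit of its axes. In particular, tripod stabilizers are trivial.

If $g,h\neq1$ fix a common arc, then their axes overlap in segments much longer than their translation lengths. So $[g,h]$ fixes an edge of almost every $T_i$, and is trivial. Thus $g$ and $h$ have the same axes and the same fixed set. It follows that a non-trivial arc stabilizer is axial and equals the stabilizer of each subarc.

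If the minimal subtree were a line, then $A$ would either normalize an axial subgroup or be a torsion-free group of isometries of $\R$. In both cases it would be abelian. So Proposition~\ref{prop:rips} applies, and the claim follows.

\medskip
Suppose that $G$ is non-abelian. Consider the decompositions of $G$ as a finite graph of groups with non-abelian vertex groups and with axial edge groups isomorphic to $\Z^2$. We allow the trivial decomposition. Let $A$ be a vertex group and $\Omega$ the set of edges at the corresponding vertex of the Bass--Serre tree. Then \eqref{eq:pair} holds for $(A,\Omega)$. We shall use that a torsion-free abelian group of rank at least 2 with $\ccd\leq2$ is $\Z^2$.

\begin{description}[style=unboxed,leftmargin=0cm]
\item[Step 1] \emph{Distinct elements of $\Omega$ have stabilizers with trivial intersection.}

Otherwise the two stabilizers generate an abelian group, so they meet in a subgroup $C\cong\Z^2$. Then $H_2(C;\Q\Omega)\to H_2(C)$ is not injective, and \eqref{eq:pair} gives $H^0(A;\Q[A/C])\neq0$. So $C$ has finite index in $A$. Thus $A$ normalizes an axial subgroup and is abelian, a contradiction.

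The decompositions under consideration are therefore uniformly acylindrical. As $G$ is finitely generated and freely indecomposable, Sela's acylindrical accessibility \cite{Se} bounds their number of edges. Take one with the largest number of edges. By the claim, $A$ splits over a subgroup $C$ that is trivial, cyclic or axial.

\item[Step 2] \emph{The group $C$ is isomorphic to $\Z^2$.}

The splitting gives $H^1(A;\Q[A/C])\neq0$: the cocycle sending $g$ to the edge path from a vertex $o$ to $go$ is unbounded. Suppose that $C$ has rank at most 1. Then $H_2(C)=0$, and by Step 1 at most one point of $\Omega$ has non-trivial stabilizer in $C$. So $H_1(C;\Q\Omega)\to H_1(C)$ is injective, contradicting \eqref{eq:pair}.

\item[Step 3] \emph{The splitting of $A$ refines the decomposition of $G$.}

Let $S\cong\Z^2$ be the stabilizer of an element of $\Omega$. If $S$ has no fixed point in the tree of the splitting, then it preserves a line, and a non-trivial element of $S$ fixes an edge. So $S$ and a conjugate of $C$ generate an abelian group and are commensurable. But then $S$ does have a fixed point.
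\end{description}

By maximality, a new vertex group $A_1$ of this refinement is abelian, so $A_1\cong\Z^2$. By Proposition~\ref{prop:pd}(2) and (4), its vertex has exactly two incident edges in the tree, both with stabilizer $A_1$. This is impossible if the splitting of $A$ is a proper amalgam. If it is an HNN extension, then $C$ is normal in $A$, so $A$ is abelian. This contradiction proves the lemma.
\end{proof}

\begin{theorem}\label{thm:singer}
Let $G$ be a residually finite $\PD^3$-group, or a residually finite rational $\PD^3$-group. Then $b_i^{(2)}(G)=0$ for all $i$.
\end{theorem}
\begin{proof}
After passing to a subgroup of index at most 2, we may assume that $G$ is a rational $\PD^3$-group. By duality it suffices to treat $\beta=b_1^{(2)}(G)$. Suppose $\beta>0$.

\begin{description}[style=unboxed,leftmargin=0cm]
\item[Step 1] Let $G_i$ be a normal subgroup of finite index, and put $R_i=R(G_i)$ and $\bar G_i=G/R_i$. By Theorem~\ref{thm:quotient}, $\bar G_i$ is virtually a free product of a free group and closed Haken 3-manifold groups. So it is finitely presented and residually finite.

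By Proposition~\ref{prop:L2}(1), there is a normal subgroup $U_i$ of finite index in $G$, with $R_i\leq U_i\leq G_i$, such that $b_1(U_i/R_i)/[G:U_i]$ is within $1/i$ of $b_1^{(2)}(\bar G_i)$. Since $H_1(R_i)=0$, we have $b_1(U_i/R_i)=b_1(U_i)$.

Choose the $G_i$ inductively, with $G_{i+1}\leq U_i$ and with trivial intersection. Applying Proposition~\ref{prop:L2}(1) to the chain $(U_i)$ gives $b_1^{(2)}(\bar G_i)\to\beta$. We may assume that $b_1^{(2)}(\bar G_i)\geq\beta/2$ for all $i$.

\item[Step 2] \emph{The groups $\bar G_i$ split over finite subgroups of bounded order.}

By Dunwoody's accessibility theorem \cite{Du}, $\bar G_i$ acts cocompactly on a tree $T$ with finite edge stabilizers and with finite or one-ended vertex stabilizers. The one-ended ones are commensurable with Haken 3-manifold groups, so all vertex stabilizers have $b_1^{(2)}=0$. We replace $T$ by a tree with a bounded number of orbits of edges.

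As $G$ is of type $\FP_2$, there is a finite simplicial 2-complex $Z$ with a connected regular $G$-cover $\wt Z$ such that $H_1(\wt Z)=0$. Then $Z_i=\wt Z/R_i$ also has $H_1(Z_i)=0$. Map $Z_i$ equivariantly to $T$, sending vertices to vertices and edges to geodesics, so that the preimage of the midpoints is a union of two-sided tracks in the sense of \cite{Du}. Each track separates $Z_i$, so the dual graph is a tree. Its edge stabilizers are finite, and its vertex stabilizers fix vertices of $T$.

The tracks descend to disjoint tracks in $Z$. By \cite[Theorem~2.2]{Du}, there is a number $\kappa$, depending only on $Z$, such that they fall into at most $\kappa$ parallelism classes. Keeping one track from each class does not change the elliptic subgroups. We obtain a tree $T'$ with at most $\kappa$ orbits of edges, which we replace by its minimal subtree.

Let $V$ be an infinite vertex stabilizer of $T'$. It lies in a one-ended vertex stabilizer $V_0$ of $T$. The group $V_0$ fixes a vertex of $T'$, and $V$ fixes only one, so $V=V_0$. Thus all vertex stabilizers of $T'$ have $b_1^{(2)}=0$, and the Mayer--Vietoris sequence gives
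$$\beta/2\leq b_1^{(2)}(\bar G_i)\leq\sum_{e}\frac1{|(\bar G_i)_e|},$$
where $e$ runs over the orbits of edges of $T'$. So some edge stabilizer has order at most $2\kappa/\beta$. Let $T_i$ be obtained by collapsing the other orbits of edges.

\item[Step 3] The group $G$ acts on each $T_i$ without a fixed point. There is $m\geq1$, independent of $i$, such that $g^m\in R_i\leq G_i$ whenever $g$ fixes an edge of $T_i$. For $g\neq1$ this happens for only finitely many $i$. By Lemma~\ref{lem:limit}, $G$ is abelian. Hence $\beta=0$, a contradiction.\qedhere
\end{description}
\end{proof}

We finish with the application to subgroups. Its proof uses Howie's towers of infinite cyclic covers \cite{Ho}.

\begin{corollary}\label{cor:subgroups}
Let $G$ be a residually finite rational $\PD^3$-group and let $H\leq G$ have a classifying space $Y$ of dimension at most 2. Then $H$ is locally indicable. Moreover:
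\begin{enumerate}
\item if $H$ is finitely generated, it is the fundamental group of a compact 3-manifold;
\item if $H$ is normal and $G/H\cong\Z$, then $G$ is the fundamental group of a closed 3-manifold.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that $H\neq1$ and that $Y$ is simplicial. We first show that $H_2(W;\ell^2H)=0$ for every finite subcomplex $W\subset Y$. If $G$ is amenable, this follows from $b_2^{(2)}(H)=0$. Otherwise $H^1(G;\ell^2G)$ is reduced, so it vanishes by Theorem~\ref{thm:singer}. For $M=\ell^2H$ the last map of Lemma~\ref{lem:ends} is injective. It factors through $H^1(G;\ell^2G)$, because $\cF_0\subset\ell^2G\subset\cF$. Hence $H_2(W;\ell^2H)\subset H_2(H;\ell^2H)=0$.

This vanishing passes from a finite 2-complex $W$ over $Y$ to any finite subcomplex $W'$ of an infinite cyclic cover of $W$. Indeed, for large $n$ the chains of $W'$ embed in the chains of $W$ with coefficients in $\ell^2H\otimes\Q[s^{\pm1}]/(s-1)^n$. That module is an iterated extension of copies of $\ell^2H$.

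Suppose that $H$ is not locally indicable. Then there are a finite connected complex $K$ with $H_1(K)=0$ and a simplicial map $K\to Y$ that is non-trivial on $\pi_1$. Let $W$ be its image. As long as $b_1(W)>0$, lift the map to a connected infinite cyclic cover of $W$, and replace $W$ by the image of the lift. The number of vertices of $W$ increases, since the cover has no section. So we reach a stage with $b_1(W)=0$, where $\chi(W)\geq1$. But the $\ell^2H$-Betti numbers of $W$ vanish in degrees 0 and 2, so $\chi(W)\leq0$, a contradiction.

In (1), the one-ended factors of $H$ are 3-manifold groups by Propositions~\ref{prop:FP} and~\ref{prop:core} and Theorem~\ref{thm:pairs}. Hence so is $H$. In (2), $G$ is locally indicable and Theorem~\ref{thm:pairs} applies.
\end{proof}

\begin{remark}
Residual finiteness is used only to produce the quotients $\bar G_i$ in Theorem~\ref{thm:singer}. We do not know whether that theorem holds without it. Nor do we know whether geometric dimension can be replaced by cohomological dimension in Corollary~\ref{cor:subgroups}; that would make every residually finite $\PD^3$-group of positive first Betti number a 3-manifold group.
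\end{remark}

\end{document}
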